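\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\uE}{\underline E}
\newcommand{\bp}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{Algebraic limits of Hermitian-Yang-Mills connections on degenerating manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
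\maketitle

\begin{abstract}
We study extensions of a reflexive sheaf across the special fibre of a degeneration of projective manifolds. We prove that the sheaf is slope semistable exactly when it has an extension, with rational weights, that is semistable on every component. This is a non-Archimedean Donaldson-Uhlenbeck-Yau theorem. We then prove that such an extension determines the limit of the Hermitian-Yang-Mills connections of the family, together with the bubbling cycle. For curves it follows that the Narasimhan-Seshadri monodromy along a vanishing cycle converges to an element of finite order.
\end{abstract}

\section{Introduction}

This paper determines what happens to Hermitian-Yang-Mills (HYM) connections when the underlying projective manifold breaks into pieces. The model for our results is the work of Chen and Sun on singular points. In \cite{CS1} they found an essentially unique \emph{optimal} extension of a reflexive sheaf across the exceptional divisor of a point blow-up. They conjectured that it determines the tangent cone and the bubbling cycle of an admissible HYM connection, and they proved this in \cite{CS2}.

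Their divisor is irreducible and has negative normal bundle. Ours is the special fibre of a degeneration, which is reducible and only semi-negative. Stability of the general fibre now has to replace negativity, and the limit connection acquires holonomy around the double locus. We fix the following notation.

\begin{itemize}
\item $R$ is an excellent discrete valuation ring with uniformizer $t$. It contains its residue field, which is algebraically closed of characteristic zero. The main examples are $\C[[t]]$ and $\C\{t\}$.
\item $\X$ is a regular, flat, projective $R$-scheme. Its generic fibre $X$ is geometrically connected of dimension $n\geq1$, and its special fibre $D=\sum D_i$ is reduced with simple normal crossings.
\item $\cL$ is a semiample line bundle on $\X$ such that $L=\cL|_X$ is ample. We call $D_i$ \emph{big} if $\cL^n\cdot D_i>0$.
\item $V$ is a reflexive sheaf of rank $r$ on $X$, and $\mu=c_1(V)\cdot L^{n-1}/(rL^n)$.
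\item $\X_N$ is the smooth orbifold obtained by taking $N$-th roots of all the $D_i$ and adjoining $\tau=t^{1/N}$. Where $t=z_1\cdots z_k$, it has the chart $x_j^N=z_j$, $\tau=x_1\cdots x_k$. The local group consists of the $k$-tuples of $N$-th roots of unity with product $1$.
\item $\sum Z_i$ is the special fibre of $\X_N$. Thus $Z_i$ is $D_i$ with an orbifold structure of order $N$ along the double locus. For a coherent sheaf $G$ on $Z_i$ we put
$$\deg G=c_1(G)\cdot\cL^{n-1}-\mu\,\rk(G)\,\cL^n\cdot D_i .$$
\end{itemize}
By semistable reduction, every polarized one-parameter degeneration with smooth general fibre takes this form after a base change and blow-ups.

\begin{defi}
\begin{itemize}
\item An \emph{extension} of $V$ of \emph{order} $N$ is a reflexive sheaf $E$ on $\X_N$ which extends the pull-back of $V$ and is invariant under the Galois group of $\tau^N=t$. We identify it with its pull-backs to the $\X_{NN'}$.
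\item The \emph{algebraic limit} of $E$ on $Z_i$ is the torsion-free sheaf $\uE_i=E|_{Z_i}$.
\item $E$ is \emph{optimal} if $\deg S\leq0$ for every $i$ and every subsheaf $S\subset\uE_i$.
\end{itemize}
\end{defi}

We always have $\sum_i\deg\uE_i=0$. So $E$ is optimal exactly when each $\uE_i$ is semistable of degree zero.

An extension is determined by its lattices at the generic points of the $Z_i$. Each lattice has a basis $\tau^{-N\alpha_a}e_a$, where $(e_a)$ is a rational frame of $V$ and $\alpha_a\in\frac1N\Z$. In other words, an extension is a choice of a norm on $V$ at each of the points $\mathrm{ord}_{D_i}$ of the Berkovich space of $X$. In this language $\cL$ is a semipositive model metric on $L$. The \emph{energy}
$$\M(E)=-\ch_2(E)\cdot\cL^{n-1}+\mu\,c_1(E)\cdot\cL^n,$$
defined precisely in Section \ref{energy}, is the non-Archimedean Donaldson functional. Optimality is the corresponding Hermitian-Einstein equation.

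For big $D_i$ let $\Gr(\uE_i)$ be the sum of the stable factors of a Seshadri filtration of $\uE_i$. A closed subset is \emph{negligible} if each of its divisorial components $\Gamma$ has $\Gamma\cdot\cL^{n-1}=0$.

\begin{thm}\label{alg}
The following hold.
\begin{enumerate}[(I).]
\item $V$ has an optimal extension if and only if it is slope semistable with respect to $L$. The order $N$ can be chosen to depend only on $r$, the denominator of $\mu$, and the integers $D_i\cdot D_j\cdot\cL^{n-1}$.
\item An extension is optimal if and only if it minimizes $\M$ among extensions of all orders.
\item For big $D_i$, the sheaf $\Gr(\uE_i)$ does not depend on the optimal extension, up to isomorphism outside a negligible set. If $\cL$ is ample and some $\uE_i$ is stable, then the optimal extension is unique up to multiplication by a rational power of $t$.
\end{enumerate}
\end{thm}

Now let $R=\C\{t\}$, so that $\X$ is a family of projective manifolds $X_t$ over a small disc. Suppose that $V$ is locally free and that $V_t=V|_{X_t}$ is polystable for $t\neq0$. We consider K\"ahler forms $\omega_t\in c_1(L)$ of one of two types.
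\begin{enumerate}[(a)]
\item $\cL$ is pulled back from $\mathcal O(1)$ by a map $\X\to\PP^m$ which embeds $X_t$ for $t\neq0$, and $\omega_t$ is the Fubini-Study form. For big $D_i$, let $\omega_i$ be the pull-back of this form to $D_i$. Let $D_i^\circ\subset D_i$ be the set of smooth points of $D$ where $\omega_i$ is positive.
\item $\cL$ is ample, and $D_i^\circ$ is the set of smooth points of $D$ on $D_i$. The $\omega_t$ converge smoothly on compact subsets of $D_i^\circ$ to a form $\omega_i$. This form dominates a K\"ahler form of $D_i$, and it extends to a positive current in $c_1(\cL|_{D_i})$ whose potential is bounded below by $\epsilon\log|\sigma|-C_\epsilon$ for every $\epsilon>0$. Here $\sigma$ defines the double locus.
\end{enumerate}
Type (a) covers every degeneration of submanifolds of $\PP^m$, however singular the limit. Type (b) covers restrictions of K\"ahler forms on $\X$. It also covers the K\"ahler-Einstein metrics when $\cL=K_\X$ is ample \cite{Tian1,Ruan,Song}.

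Let $H_t$ be a Hermitian-Einstein metric on $V_t$ and $A_t$ its connection. The Yang-Mills energy of $A_t$ is topological, so the compactness theory of \cite{Tian2,BS} applies locally on each big $D_i^\circ$. Every sequence $t\to0$ has a subsequence with a limit $(E_\infty,A_\infty,C_\infty)$. Here $E_\infty$ is a reflexive sheaf on $D_i^\circ$, $A_\infty$ is an admissible HYM connection on it, and the \emph{bubbling cycle} $C_\infty$ is the effective analytic cycle of codimension two with
$$\ch_2(A_t)\to\ch_2(A_\infty)-C_\infty$$
as currents. Modulo gauge, the convergence is smooth outside $\Sigma=|C_\infty|\cup\Sing(E_\infty)$.

\begin{thm}\label{an}
Let $\omega_t$ be of type (a) or (b), let $E$ be any optimal extension of $V$, and let $D_i$ be big. Then the limit $(E_\infty,A_\infty,C_\infty)$ on $D_i^\circ$ does not depend on the subsequence. More precisely:
\begin{enumerate}[(I).]
\item $E_\infty\simeq\Gr(\uE_i)^{**}|_{D_i^\circ}$, and $A_\infty$ is the direct sum of the unique adapted HYM connections on the stable factors (see Definition \ref{adapted}).
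\item $C_\infty$ is the codimension two cycle of $\Gr(\uE_i)^{**}/\Gr(\uE_i)$ on $D_i^\circ$. In particular the convergence is smooth wherever $\Gr(\uE_i)$ is locally free.
\item Suppose $\omega_t$ is the restriction of a K\"ahler form on $\X$ and some $\uE_j$ is stable. Let $K$ be a smooth metric on the locally free locus of $E$. After multiplying $H_t$ by constants, $\log(K^{-1}H_t)=o(\log|t|^{-1})$ locally uniformly on that locus in each $D_i^\circ$.
\end{enumerate}
\end{thm}

Part (III) says that the complex Hermitian-Einstein metrics converge, on a logarithmic scale, to the non-Archimedean one. For curves we obtain a monodromy theorem for unitary bundles.

\begin{cor}\label{curves}
Let $V_t$ be a family of stable bundles of rank $r$ and degree zero on degenerating curves, as above. Let $\rho_t:\pi_1(X_t)\to U(r)$ be the Narasimhan-Seshadri representations. Then each $\rho_t|_{\pi_1(D_i^\circ)}$ converges up to conjugation as $t\to0$. The limit of the monodromy along each vanishing cycle has order dividing an integer $N$ that depends only on $r$ and the dual graph of $D$.
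\end{cor}

The weights are needed already in rank one. Let two curves $D_1,D_2$ meet in $m\geq2$ points, and let $V$ extend to a line bundle of degrees $(1,-1)$. Twisting by $D_1$ changes the degrees by $(-m,m)$, so no extension of order one is optimal. Twisting by $Z_1$ on $\X_m$ gives an optimal extension, and the monodromy along each vanishing cycle tends to $e^{\pm2\pi\sqrt{-1}/m}$. Section \ref{examples} contains further examples.

\begin{rmk}
Theorem \ref{alg} concerns model metrics on $L$. We do not treat general continuous semipositive metrics, or collapsing Calabi-Yau metrics. When no $\uE_j$ is stable, we identify the limit connection but not the growth rate of $H_t$.
\end{rmk}

For smooth $D$, Theorem \ref{alg} is Langton's theorem \cite{La}. Hada \cite{Ha} extended the optimal extensions of \cite{CS1} to quasi-regular valuations centred at a point. The idea that the Donaldson-Uhlenbeck-Yau theorem should have a non-Archimedean form is due to Kontsevich and his collaborators, in their programme of categorical K\"ahler geometry (compare \cite{HKKP}). The analogous Calabi-Yau theorem is in \cite{BFJ}.

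On a fixed manifold, limits of HYM connections are described algebraically in \cite{SW,GSTW,Zh}, and \cite{Kl} lets the K\"ahler class vary. The closest result to Theorem \ref{an} is that of Chen and Wentworth \cite{CW}, who treat degenerations with normal central fibre. For curves, Daskalopoulos and Wentworth \cite{DW} showed how flat connections degenerate to parabolic bundles. Here we start from the holomorphic family instead, and the weights have to be found.

Several of our tools are borrowed. Hecke transforms and a discreteness argument are used as in \cite{CS1}. The lower bound for $\M$ rests on Faltings' criterion for semistability. Lemma \ref{identity} and the passage from diverging eigenvalues to subsheaves come from Uhlenbeck-Yau and Simpson \cite{UY,Si}. Multiplicities are computed on transversal slices as in \cite{SW}.

\section{Hecke transforms with weights}

\subsection{The energy}\label{energy}

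A product of two divisors will always include the factor $\cL^{n-1}$. Thus $Z_i\cdot Z_j\geq0$ for $i\neq j$, and $Z_i^2=-\sum_{j\neq i}Z_i\cdot Z_j$. For a coherent sheaf $G$ on $Z_i$ put
$$e(G)=\deg G-\tfrac12\rk(G)\,Z_i^2 .$$
This is additive. If $G$ is torsion on $Z_i$, then $e(G)\geq0$ is the degree of its cycle of codimension two in $\X_N$, so it does not depend on which component containing $G$ is used.

A coherent sheaf $T$ supported on the special fibre has a finite filtration whose quotients live on single components. Let $e(T)$ be the sum of their values. By the Schreier refinement theorem, $e$ is well defined and additive.

The map $\pi:\X_{NN'}\to\X_N$ is flat and $\pi^*Z_i=N'Z_i'$. The map $Z_i'\to Z_i$ has degree one, and $Z_i'\cdot Z_j'=Z_i\cdot Z_j/N'$. For $G$ on $Z_i$, the sheaf $\pi^*G$ is filtered by the twists of $G|_{Z_i'}$ by $-jZ_i'$, $0\leq j<N'$. Summing gives $e(\pi^*T)=N'e(T)$.

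Hence there is a unique function $\M$ on torsion-free sheaves extending $V$ which vanishes on a chosen extension $E^0$ of order one, is unchanged by pull-back, and satisfies
\begin{equation}\label{defM}
\M(E')=\M(E)+\tfrac1N\,e(E/E')\qquad\text{for }E'\subset E\text{ on }\X_N .
\end{equation}
Adding one component at a time, we find for $B=\sum b_iZ_i$ that
\begin{equation}\label{twist}
N\big(\M(E(B))-\M(E)\big)=-\sum b_i\deg\uE_i-\tfrac r2B^2 .
\end{equation}
In particular $\M(\tau E)=\M(E)$. Since $E/(E\cap E')\simeq(E+E')/E'$, and since taking the reflexive hull does not increase $\M$, we also have
\begin{equation}\label{submod}
\M(E\cap E')+\M\big((E+E')^{**}\big)\leq\M(E)+\M(E').
\end{equation}

\subsection{Transforms along flags}

Let $E$ be an extension of order $N$. For each $i$ choose a full flag $F_{i,1}\subset\dots\subset F_{i,r}=\uE_i$ of saturated subsheaves, with rank one quotients $L_{i,a}$. Choose also weights
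\begin{equation}\label{cell}
1\geq\alpha_{i,1}\geq\dots\geq\alpha_{i,r}\geq0
\end{equation}
in $\frac1{N'}\Z$, and put $n_{i,a}=N'\alpha_{i,a}$.

\begin{defi}
The \emph{Hecke transform} $E_\alpha\supset\pi^*E$ is the reflexive sheaf on $\X_{NN'}$ whose lattice at the generic point of $Z_i'$ is spanned by the $(\tau')^{-n_{i,a}}e_a$. Here $(e_a)$ is a basis of $E$ at the generic point of $Z_i$ adapted to the flag, and $(\tau')^{N'}=\tau$.
\end{defi}

The sheaf $E_\alpha$ is Galois invariant if the steps of the flags at which the weights jump are invariant. This is automatic for $N=1$. For weights in $\{0,1\}$ we recover, up to a twist, the Hecke transforms of \cite{CS1}.

Let $W$ be a component of $Z_i\cap Z_j$, $i<j$, and let $w_W=W\cdot\cL^{n-1}\geq0$. At the generic point of $W$ the sheaf $E$ is locally free and both flags consist of sub-bundles. Let $\sigma_W$ be the permutation that gives their relative position there.

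\begin{prop}\label{formula}
We have
$$N\big(\M(E_\alpha)-\M(E)\big)=-\sum_{i,a}\alpha_{i,a}\deg L_{i,a}+Q(\alpha),$$
where
$$Q(\alpha)=\frac12\sum_Ww_W\sum_a\big(\alpha_{i,a}-\alpha_{j,\sigma_W(a)}\big)^2 .$$
\end{prop}

\begin{proof}
We may ignore subsets of codimension three. Let $T=E_\alpha/\pi^*E$, and let $T_i\subset T$ be the quotient obtained by using the weights along $Z_i$ alone. Filter $T_i$ by pole order. The piece of order $k$ is the pull-back of $F_{i,a}$ twisted by $kZ_i'$, where $a$ is the number of indices $b$ with $n_{i,b}\geq k$. Therefore
$$e(T_i)=\sum_a\Big(n_{i,a}\deg L_{i,a}+\tfrac12n_{i,a}^2(Z_i')^2\Big).$$

At the generic point of $W$, choose a basis of the fibre of $E$ adapted to both flags. Lift each vector along $Z_i$ and along $Z_j$ inside the appropriate steps of the flags. The two lifts glue on $Z_i\cup Z_j$ and extend to a basis $(e_a)$ of $E$. In a chart of $\X_{NN'}$, the sheaf $E_\alpha$ then has the basis $x_i^{-n_{i,a}}x_j^{-n_{j,\sigma_W(a)}}e_a$. So $\bigoplus T_i\to T$ is injective, and its cokernel has length $\sum_an_{i,a}n_{j,\sigma_W(a)}$ along the preimage of $W$. That preimage has degree $w_W/N'$. Hence
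$$\frac{e(T)}{N'}=\sum_{i,a}\Big(\alpha_{i,a}\deg L_{i,a}+\tfrac12\alpha_{i,a}^2Z_i^2\Big)+\sum_Ww_W\sum_a\alpha_{i,a}\alpha_{j,\sigma_W(a)} .$$
Now use \eqref{defM} and $Z_i^2=-\sum_{W\subset Z_i}w_W$.
\end{proof}

\subsection{Seshadri filtrations}\label{JH}

Let $Z_i$ be big. A map between semistable torsion-free sheaves of degree zero on $Z_i$ has an image of degree zero, which is saturated outside a negligible set. The usual Jordan-H\"older argument then shows that the stable factors are unique, up to order and up to isomorphism outside a negligible set.

No negligible divisor meets $D_i^\circ$, so $\Gr^{**}$ is well defined there. So is the codimension two cycle of $\Gr^{**}/\Gr$. Indeed, let $S\neq S'$ be the first steps of two filtrations, and let $T$ be the saturation of $S\oplus S'$. On $D_i^\circ$ we have $T^{**}=S^{**}\oplus S'^{**}$. By the snake lemma, the filtrations $S\subset T$ and $S'\subset T$ both contribute the cycle of $T^{**}/T$. The claim follows by induction on the rank.

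\section{Proof of Theorem \ref{alg}}

\subsection{Proof of (I)}

Suppose $E$ is optimal. Let $V'\subset V$ be saturated, and let $E'\subset E$ be its saturated extension. Then $E'|_{Z_i}\subset\uE_i$, so
$$c_1(V')\cdot L^{n-1}-\mu\rk(V')L^n=\sum_i\deg(E'|_{Z_i})\leq0 .$$
Thus $V$ is semistable. For the converse, assume that $V$ is semistable.

\begin{lem}\label{lower}
$\M$ is bounded below on extensions of order one.
\end{lem}

\begin{proof}
First let $n=1$. In this case we allow any residue field of characteristic zero. By Faltings' criterion \cite[Theorem I.2]{Fa}, semistability gives a non-zero vector bundle $F$ on $X$ with $H^0(V\otimes F)=H^1(V\otimes F)=0$. The criterion produces $F$ over a finite extension of the ground field, and we push it forward. Extend $F$ to a vector bundle on the regular surface $\X$.

For every extension $E$ we have $H^0(\X,E\otimes F)=0$, and $H^1(\X,E\otimes F)$ has finite length $h(E)\geq0$. If $E'\subset E$ has quotient $T$, then $h(E')-h(E)=\chi(T\otimes F)$. By Riemann-Roch on the curves $D_i$, this equals $\rk(F)e(T)$ plus a fixed linear function of the generic lengths of $T$. So if $\det E=(\det E^0)(B)$, then
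$$\rk(F)\,\M(E)=h(E)-h(E^0)+\kappa(B)$$
with $\kappa$ linear.

It follows that $\M$ is bounded below on those $E$ for which $B$ has coefficients in $[0,r)$. For such $E$ the vector $(\deg\uE_i)_i$ takes finitely many values, each with sum zero. Every extension is a twist of such an $E$. The intersection form is negative semi-definite with kernel spanned by $D$, so \eqref{twist} gives a uniform lower bound.

Now let $n\geq2$. Take $m$ large, with $m\cL$ globally generated. Let $S$ be the intersection of $n-1$ generic members of $|m\cL|$. It is defined over the discrete valuation ring $R[u]_{(t)}$, where $u$ denotes the coefficients of the members. The universal intersection is a vector bundle over $\X$. Hence $S$ is a regular surface, flat over $\X$, and its special fibre is reduced with normal crossings. Its generic fibre is a geometrically connected curve, on which $V$ is semistable by the restriction theorem \cite{Fl}. Restriction to $S$ is exact, preserves reflexivity, and multiplies $e$ by $m^{n-1}$. So the case $n=1$ applies.
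\end{proof}

\begin{prop}\label{min}
$\M$ attains its minimum on the set of all extensions, at an extension whose order is bounded as in (I).
\end{prop}

\begin{proof}
A Galois invariant lattice has a basis of eigenvectors. So every extension has the form $E_\alpha$, with $E$ of order one and suitable flags and weights. Fix $E$ and the flags. By Proposition \ref{formula}, $\M(E_\alpha)$ is the restriction to rational points of a function
$$\varphi(\alpha)=\M(E)-\sum\alpha_{i,a}\deg L_{i,a}+Q(\alpha)$$
on the polytope $P$ defined by \eqref{cell}. Let $q$ be the denominator of $\mu$. The constant term lies in $\frac1{2q}\Z$ and the linear coefficients lie in $\frac1q\Z$. The form $Q\geq0$ belongs to a finite list determined by $r$ and the numbers $D_i\cdot D_j$.

The vertices of $P$ have coordinates in $\{0,1\}$, so they give extensions of order one. The affine function $\varphi-Q$ attains its minimum at a vertex, and $Q$ is bounded on $P$. By Lemma \ref{lower}, $\varphi\geq-C$, with $C$ independent of $E$ and the flags.

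Choose a minimum point of $\varphi$ that lies in a face of $P$ of least possible dimension. Then $Q$ is positive definite along that face. Otherwise $\varphi$ would be constant on a line through the point, and we could move to a smaller face. The point is therefore the unique critical point of $\varphi$ on the affine span of the face. By Cramer's rule its coordinates lie in $\frac1N\Z$, where $N$ depends only on $q$ and the finite list.

So the minima of all the functions $\varphi$ are attained by extensions of order $N$. They lie in a fixed discrete subgroup of $\mathbb Q$ and are bounded below. One of them is the least.
\end{proof}

\begin{lem}\label{firstvar}
A minimizer of $\M$ is optimal.
\end{lem}

\begin{proof}
Suppose that $E$ has order $N$ and that some $\uE_i$ has a subsheaf of positive degree. The degrees of its subsheaves are bounded above and have bounded denominators. The sum of two subsheaves of maximal degree again has maximal degree. So there is a largest such subsheaf $S$, and it is saturated and Galois invariant. Give weight $1/N'$ to $S$, and weight $0$ to $\uE_i/S$ and to all other components. By Proposition \ref{formula}, $N\M$ changes by $-\deg S/N'+O(N'^{-2})$. This is negative for large $N'$.
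\end{proof}

Proposition \ref{min} and Lemma \ref{firstvar} prove (I).

\subsection{Proof of (II) and (III)}

One direction of (II) is Lemma \ref{firstvar}. For the other, let $E$ be optimal and let $E'$ be any extension. We may assume that they have the same order. Optimality is preserved by pull-back, because saturated subsheaves on $Z_i$ and $Z_i'$ correspond and have the same degree.

If $\tau E\subset E'\subset E$, then $E'$ is a transform of the optimal extension $\tau E$ with weights in $\{0,1\}$. Proposition \ref{formula} gives $\M(E')\geq\M(\tau E)=\M(E)$.

In general we rescale $E'$ so that $\tau^cE\subset E'\subset E$, and use induction on $c$. The sheaf $(E'+\tau E)^{**}$ lies between $\tau E$ and $E$, so its energy is at least $\M(\tau E)$. By \eqref{submod}, $\M(E')\geq\M(E'\cap\tau E)$. The sheaf $E'\cap\tau E$ lies between $\tau^{c-1}(\tau E)$ and $\tau E$, so its energy is at least $\M(E)$ by induction. This proves (II).

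For (III), let $E$ and $E'$ be optimal of the same order, and put $E^{(c)}=E\cap\tau^{-c}E'$. By (II) and \eqref{submod}, every $E^{(c)}$ is a minimizer, hence optimal. It equals $E$ for $c\gg0$ and $\tau^{-c}E'$ for $c\ll0$. Moreover $\tau E^{(c)}\subset E^{(c-1)}\subset E^{(c)}$. Inclusion and multiplication by $\tau$ induce maps
$$a:\uE^{(c-1)}_i\to\uE^{(c)}_i,\qquad b:\uE^{(c)}_i\to\uE^{(c-1)}_i .$$
At the generic point of $Z_i$ we have $\ker a=\operatorname{im}b$ and $\ker b=\operatorname{im}a$. By Section \ref{JH}, both sheaves have as stable factors those of $\operatorname{im}a$ together with those of $\operatorname{im}b$. This proves the first claim.

Suppose that $\cL$ is ample and $\uE_i$ is stable. Then $a$ or $b$ is generically invertible on $Z_i$. Its cokernel has degree zero, so it is invertible at the generic points of each $Z_i\cap Z_j$. It is then generically invertible on $Z_j$, and by connectedness on every component. So $E^{(c-1)}$ equals $E^{(c)}$ or $\tau E^{(c)}$ for every $c$, and (III) follows. \qed

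\section{Proof of Theorem \ref{an}}

A destabilizing subsheaf of $V$ would destabilize $V_t$ for small $t\ne0$. So $V$ is semistable, and we fix an optimal extension $E$ on $\X_N$. We regard $X_t$ as a fibre of $\X_N$. On $X_t$ the letter $\omega$ means $\omega_t$, and on $D_i^\circ$ it means $\omega_i$. We use $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bp$. For a matrix $\zeta$ of $(0,1)$-forms, a real function $v$ and a Hermitian metric $K$ we write
$$|\zeta|^2=\frac{\sqrt{-1}}{2\pi}\sum\overline{\zeta_{bc}}\wedge\zeta_{bc}\wedge\omega^{n-1},\qquad|dv|^2=|\bp v|^2,$$
$$\Theta_K=\frac{\sqrt{-1}}{2\pi}F_K\wedge\omega^{n-1}-\mu\,\omega^n\,\mathrm{Id}.$$
These are forms of top degree. The Hermitian-Einstein equation is $\Theta_H=0$.

\subsection{Reference metrics}

The sheaf $E$ is locally free outside a subset of the central fibre of codimension at least three in $\X_N$. Blow up over this subset to obtain a smooth orbifold $\Y$ on which the pull-back of $E$ modulo torsion is a vector bundle. The class $\cL^{n-1}$ vanishes on the new components. Fix a smooth metric $K$ on this bundle. For big $D_i$, let $U_i\subset D_i^\circ$ be the set where $E$ is locally free.

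A \emph{model} of a big $Z_i$ is a smooth projective orbifold with a birational morphism to $Z_i$. For every smooth closed $(1,1)$-form $\theta$ on a model,
\begin{equation}\label{mass}
\int_{D_i^\circ}\theta\wedge\omega^{n-1}=[\theta]\cdot\cL^{n-1},\qquad\int_{D_i^\circ}\omega^n=\cL^n\cdot D_i .
\end{equation}
In case (a) this is clear. In case (b) we may assume that $\theta$ is K\"ahler, and pass to a generically finite cover by a manifold. By \cite[Theorem 1.16]{BEGZ}, the non-pluripolar mass does not increase when potentials with small unbounded locus become more singular. The potential of $\omega_i$ lies between a constant and $\epsilon\log|\sigma|-C_\epsilon$. Letting $\epsilon\to0$ gives \eqref{mass}.

Let $S\subset\uE_i$ be saturated, with orthogonal projection $p$ and second fundamental form $\beta$. Apply \eqref{mass} on a model where $S$ becomes a sub-bundle. The exceptional divisors are negligible, so
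\begin{equation}\label{CW}
\deg S=\int\tr(p\,\Theta_K)-\int|\beta|^2 .
\end{equation}

\begin{lem}\label{tight}
The integrals $\int_{X_t}|\Theta_K|$ are bounded. For every $\epsilon>0$ there are a smooth metric $K_\epsilon$ on $\Y$, equal to $K$ near the big components, and a compact set $\Omega\subset\bigcup U_i$ such that
$$\limsup_{t\to0}\int_{X_t\setminus\Omega}|\Theta_{K_\epsilon}|\leq\epsilon .$$
Here $\Omega$ is transported to $X_t$ by a smooth local trivialization of the family.
\end{lem}

\begin{proof}
Let $\theta$ be a K\"ahler form on $\Y$. Then $|\Theta_K|\leq C(\theta\wedge\omega^{n-1}+\omega^n)$, and the integral of the right side over $X_t$ is cohomological. In case (b), \eqref{mass} shows that this integral equals the sum of the corresponding integrals over the $U_i$. So no mass escapes from large compact sets, and $K_\epsilon=K$ will do.

In case (a) the form $\omega$ is smooth on $\Y$. The measures $|\Theta_K|$ on $X_t$ therefore converge to those on the components of the central fibre. Apart from the big components, mass is carried only by those $Z$ whose image in $\PP^m$ has dimension $n-1$. Take the Stein factorization of the map from such a $Z$ to its image. On $Z$, the form $\Theta_K$ is the curvature along the fibres times a volume form from the base. Optimality says that $E$ is semistable of degree zero on a general fibre $C$, which is a compact orbifold curve.

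The stable factors of $E|_C$ are unitary flat \cite{MS}. Rescaling along a Seshadri filtration gives a metric $Ke^b$ on $E|_C$ with $\int_C|F|$ as small as we wish. Near a point of a curve there are logarithmic cut-off functions $\chi$ with $\int(|d\chi|^2+|dd^c\chi|)$ arbitrarily small. So we may assume that $b$ vanishes near the other components. The smallness persists on nearby fibres.

Cover all but a small measure of the base by finitely many disjoint open sets on which such a $b$ is chosen. Multiply each $b$ by a cut-off function from the base. These functions are constant along the fibres, so the resulting error is bounded by a constant times the measure of the transition region, which we make small. Finally extend $b$ to $\Y$, with support away from the other components.
\end{proof}

\subsection{Adapted metrics}

Fix a big $Z_i$. Functions in this subsection are defined on Zariski open subsets of $D_i^\circ$.

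\begin{defi}
A function $v$ is \emph{slow} if for all large $a$ there is a Lipschitz function $0\leq\psi_a\leq1$, with compact support in the domain of $v$, such that $|v|\leq a$ on its support and, as $a\to\infty$,
$$\psi_a\to1\ \text{ almost everywhere},\qquad a\int|d\psi_a|^2\to0 .$$
\end{defi}

Taking products of the $\psi_a$, we see that sums and constant multiples of slow functions are slow.

\begin{lem}\label{slow}
\begin{enumerate}[(i)]
\item A locally Lipschitz function $v$ with $\int_{a<|v|<2a}|dv|^2=o(a)$ is slow. Slowness is preserved by shrinking the domain.
\item If $\sigma$ defines a negligible divisor on a model, then $\log|\sigma|^2$ is slow.
\item Let $v$ be smooth and slow, and let $dd^cv\wedge\omega^{n-1}=\rho+\rho'$ with $\rho$ integrable and $\rho'\geq0$. Then $\int\rho'\leq-\int\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma$ define any effective divisor $\Gamma$ on a model. Put $\ell=\log|\sigma|^2\leq0$, and let $\theta$ be the curvature form of the metric used. Take a smooth convex function $\gamma$ which is constant on $(-\infty,-3]$, has slope one on $[-\frac12,\infty)$, and has $\gamma''>0$ on $[-2,-1]$. Applying \eqref{mass} to the exact form $dd^c\gamma(\ell/a)$ gives
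$$\frac1a\int\gamma''(\ell/a)|d\ell|^2=\int\gamma'(\ell/a)\,\theta\wedge\omega^{n-1}\longrightarrow\Gamma\cdot\cL^{n-1}.$$
So $\int_{a<|\ell|<2a}|d\ell|^2$ is $O(a)$, and it is $o(a)$ if $\Gamma$ is negligible.

The first estimate gives cut-off functions $\chi_b\to1$, depending on $\ell/b$ and vanishing near $\Gamma$, with $\int|d\chi_b|^2=O(1/b)$. For (i), multiply a cut-off function of $|v|/a$ by $\chi_{a^2}$, where $\Gamma$ contains the complement of the domain. The second estimate then gives (ii).

For (iii), integration by parts and the Cauchy-Schwarz inequality give
$$\int\psi_a^2e^{v/a}\,dd^cv\wedge\omega^{n-1}\leq a\int e^{v/a}|d\psi_a|^2\longrightarrow0 .$$
The weights $\psi_a^2e^{v/a}$ are bounded and tend to $1$. Use dominated convergence for $\rho$ and Fatou's lemma for $\rho'$.
\end{proof}

Let $G$ be a torsion-free sheaf on $Z_i$. A \emph{reference metric} on $G$ is a smooth metric on a vector bundle on a model, where the bundle agrees with $G$ outside a negligible set. The metric $K$ induces reference metrics on the quotients of any saturated filtration of $\uE_i$.

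\begin{defi}\label{adapted}
A metric $H$ on $G$ over a Zariski open set is \emph{adapted} if $|\log(K^{-1}H)|$ is slow for a reference metric $K$. An \emph{adapted HYM connection} is the Chern connection of an adapted Hermitian-Einstein metric.
\end{defi}

By Lemma \ref{slow}(ii), this does not depend on the reference metric, and it is preserved by isomorphisms outside a negligible set.

\begin{prop}\label{poly}
Let $G$ be semistable of degree zero, and let $H$ be an adapted Hermitian-Einstein metric on it. Then over a Zariski open set $(G,H)$ is an orthogonal sum of adapted Hermitian-Einstein metrics on the stable factors of $G$. Any two adapted Hermitian-Einstein metrics on $G$ have the same connection.
\end{prop}

\begin{proof}
Let $S\subset G$ be saturated of degree zero, and let $\beta_H$ be its second fundamental form for $H$. The function $v=\log(\det H|_S/\det K|_S)$ is slow, and
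$$dd^cv\wedge\omega^{n-1}=\tr\Theta_{K|_S}+|\beta_H|^2 .$$
The first term is integrable with integral $\deg S=0$. By Lemma \ref{slow}(iii), $\beta_H=0$. So $(G,H)$ splits as $S\oplus G/S$. The induced metrics are adapted, and we use induction on the rank.

Let $H'=Hh$ be a second such metric. The equations give $dd^c\tr h\wedge\omega^{n-1}=|(\bp h)h^{-1/2}|^2$, and this dominates $|d\tr h|^2/\tr h$. So the slow function $v=\log(1+\tr h)$ satisfies
$$dd^cv\wedge\omega^{n-1}\geq(1+\tr h)^{-2}\,|(\bp h)h^{-1/2}|^2 .$$
By Lemma \ref{slow}(iii), $\bp h=0$. Since $h$ is self-adjoint, it is parallel.
\end{proof}

\subsection{The limiting filtration}

Take a sequence $t\to0$ along which $A_t$ has a limit on every big component. We pass to further subsequences without comment.

Write $H_t=Ke^s$, and let $\lambda_1\leq\dots\leq\lambda_r$ be the eigenvalues of $s$. The identity map $g:(V_t,K)\to(V_t,H_t)$ has a polar decomposition $g=ue^{s/2}$. The difference of the two $\bp$-operators on $(V_t,K)$ is
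$$\zeta=u^{-1}\circ\bp_{A_t}\circ u-\bp=e^{s/2}\circ\bp\circ e^{-s/2}-\bp .$$

\begin{lem}\label{identity}
For every smooth non-decreasing function $f$,
\begin{equation}\label{key}
\int_{X_t}\tr\big((1-f(s))\Theta_K\big)=\int_{X_t}I_f,
\end{equation}
where, in an orthonormal eigenbasis of $s$,
$$I_f=\sum_{b,c}\big(f(\lambda_b)-f(\lambda_c)\big)\coth\Big(\frac{\lambda_b-\lambda_c}4\Big)|\zeta_{bc}|^2 .$$
The coefficient is read as $4f'(\lambda_b)$ when $\lambda_b=\lambda_c$.
\end{lem}

\begin{proof}
We have $\Theta_{H_t}=0$, $\int\tr\Theta_K=0$ and $F_{H_t}-F_K=\bp(e^{-s}\partial_Ke^s)$. Pair the last equation with $f(s)\,\omega^{n-1}$ and integrate by parts. With $x=\lambda_b-\lambda_c$, the entry $(b,c)$ contributes
$$\big(f(\lambda_b)-f(\lambda_c)\big)\frac{e^x-1}{x^2}\,|(\bp s)_{bc}|^2 .$$
Finally $\zeta_{bc}=-x^{-1}(e^{x/2}-1)(\bp s)_{bc}$ and $(e^x-1)/(e^{x/2}-1)^2=\coth(x/4)$.
\end{proof}

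All terms of $I_f$ are non-negative. The terms with equal eigenvalues dominate a fixed multiple of $f'(\lambda_b)|d\lambda_b|^2$ almost everywhere. With Lemma \ref{tight}, this gives
\begin{equation}\label{levels}
\int_{X_t\cap\{c<\lambda_b<c+1\}}|d\lambda_b|^2\leq C\qquad\text{for all }c\in\mathbb R .
\end{equation}

Fix a big component and drop the index $i$. Let $m_b=m_b(t)$ be a median of $\lambda_b$ on a fixed ball in $U$. Apply the Sobolev inequality, on a relatively compact domain in $U$ containing the ball, to the positive and negative parts of $\lambda_b-m_b$ truncated at height $a\geq1$. By \eqref{levels}, the set where $|\lambda_b-m_b|\geq a$ has volume at most $Ca^{-q/2}$ for some $q>2$. Hence
\begin{equation}\label{L1}
\lambda_b-m_b\ \text{ is bounded in }L^1_{\rm loc}(U).
\end{equation}

We may assume that each $m_{b+1}-m_b$ converges or tends to infinity. This divides the indices into consecutive \emph{blocks} $1,\dots,l$, separated by the gaps that tend to infinity. Let $m^j$ be one of the medians in block $j$.

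\begin{lem}\label{blocks}
There is an open set $U'$, the complement of a proper analytic subset of $U\setminus\Sigma$, with the following properties.
\begin{enumerate}[(i)]
\item On $U'$ the sums of eigenspaces of $s$ belonging to the blocks converge smoothly, as do their images under $g$. This gives orthogonal splittings $\uE=\bigoplus E^j$ and $E_\infty=\bigoplus E^j_\infty$. On block $j$, the map $e^{-m^j/2}g$ converges smoothly to an isomorphism $\phi_j:E^j\to E^j_\infty$.
\item $S_j=E^1\oplus\dots\oplus E^j$ and $T_j=E_\infty^{j+1}\oplus\dots\oplus E_\infty^l$ are holomorphic sub-bundles, and $\phi_j:S_j/S_{j-1}\to T_{j-1}/T_j$ is holomorphic. All of these are meromorphic on $U\setminus\Sigma$.
\item $u$ and $\zeta$ converge smoothly on $U'$. In the limit, the entries of $\zeta$ joining a block $\leq j$ to a block $>j$ have total square norm $|\beta_j|^2+|\gamma_j|^2$. Here $\beta_j$ and $\gamma_j$ are the second fundamental forms of $S_j$ and $T_j$.
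\end{enumerate}
\end{lem}

\begin{proof}
Put $G_k=\exp\big(-\frac12(m_{r-k+1}+\dots+m_r)\big)\Lambda^kg$. The logarithm of its squared operator norm is $\sum_{b>r-k}(\lambda_b-m_b)$. This function is bounded in $L^1_{\rm loc}$ by \eqref{L1}. Its Laplacian is locally bounded below, because $G_k$ is holomorphic, $K$ is smooth and $H_t$ is Hermitian-Einstein. So $G_k$ is locally bounded. On $U\setminus\Sigma$ it converges smoothly to a holomorphic section that is not identically zero. Let $U'$ be the set where none of these limits vanishes. On $U'$ each $\lambda_b-m_b$ converges locally uniformly.

Let $k$ be the number of indices in the blocks $>j$. The top singular value of $G_k$ is simple, and the others tend to zero on $U'$. So the top singular lines in the source and the target converge smoothly. They are the determinants of the sum of the blocks $>j$ and of its image. The limit of $G_k$ has rank one, and its kernel and image define $S_j$ and $T_j$.

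If $e$ spans the top singular line and $v$ lies in block $j$, then $G_{k+1}(e\wedge v)=G_k(e)\wedge e^{-m_{r-k}/2}gv$. This gives the convergence to $\phi_j$, and expresses $\phi_j$ through the limits of $G_k$ and $G_{k+1}$. This proves (i) and (ii).

On each block $u$ is the unitary part of $e^{-m^j/2}g$, so $u$ and $\zeta$ converge. In the limit, $\bp$ preserves $S_j$, while $u^{-1}\circ\bp_{A_\infty}\circ u$ preserves $S_j^\perp=u^{-1}T_j$. The remaining off-diagonal parts of these two operators are $\beta_j$ and $\gamma_j$.
\end{proof}

\begin{lem}\label{extend}
If $\int|\beta_j|^2<\infty$, then $S_j$ extends to a saturated algebraic subsheaf of $\uE_i$.
\end{lem}

\begin{proof}
In a rational frame of $\uE_i$, the ratios of the Pl\"ucker coordinates of $S_j$ are meromorphic functions on $U\setminus\Sigma$. By Levi's theorem they are meromorphic on $D_i^\circ$.

Let $\Gamma\subset Z_i\setminus D_i^\circ$ be a prime divisor that is not negligible. Near a general point of $\Gamma$, choose $n-1$ functions $z'$ that restrict to coordinates on $\Gamma$ and are pulled back from the projective image defined by a multiple of $\cL$. In both cases (a) and (b), $\omega^{n-1}$ dominates a multiple of the volume form in $z'$. So on almost every transversal punctured disc $\{z'=\text{const}\}$, the map to the Grassmannian defined by $S_j$ has finite area. It therefore extends over the puncture. A meromorphic function that extends along a set of slices of positive measure extends meromorphically \cite[Chapter 1]{Siu}. So our functions extend across the general point of $\Gamma$.

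They are now meromorphic outside a subset of codimension two of the normal variety obtained from $D_i$ by contracting with $\cL$. By Levi's theorem they are meromorphic everywhere, hence rational.
\end{proof}

\subsection{Proof of (I)}

The next proposition is where optimality on all components is used at once.

\begin{prop}\label{noloss}
On each big component, every $S_j$ is algebraic of degree zero and every $\gamma_j$ vanishes. Every eigenvalue $\lambda$ of $\log(\phi_j^*\phi_j)$ satisfies
\begin{equation}\label{tail}
\int_{a<|\lambda|<2a}|d\lambda|^2=o(a)\qquad(a\to\infty).
\end{equation}
\end{prop}

\begin{proof}
Fix one component and one block $j$ on it, and let $m=m^j(t)$. On every big component, $s-m$ converges blockwise to a limit $s_\infty$, which is $+\infty$ or $-\infty$ on the blocks whose medians are not at bounded distance from $m$. On $U_i'$ let $S_i^+$ be the sum of the blocks where $s_\infty<+\infty$. Let $p_i$ be the projection onto it, and let $\beta_i^+,\gamma_i^+$ be the corresponding forms in Lemma \ref{blocks}(iii).

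Choose a smooth non-decreasing $f$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and put $f_a(x)=f(x-a)$. Apply \eqref{key} with the function $f_a(\cdot-m)$ and the metric $K_\epsilon$ of Lemma \ref{tight}. Near the big components $K_\epsilon=K$, so $s$ and $\zeta$ are unchanged there. Let $t\to0$ and then $\epsilon\to0$. We use dominated convergence on the left and Fatou's lemma on the right, and obtain
$$\sum_i\int\tr\big((1-f_a(s_\infty))\Theta_K\big)\geq\sum_i\int_{U_i'}\lim_{t\to0}I_{f_a(\cdot-m)} .$$

Now let $a\to+\infty$. On the left, $1-f_a(s_\infty)\to p_i$. On the right, the coefficient of an entry of $\zeta$ joining $S_i^+$ to its complement increases to $1$. We keep these entries and the terms with equal eigenvalues. For a constant $c>0$ and each finite eigenvalue $\lambda$ of $s_\infty$, this gives
\begin{equation}\label{ineq}
\sum_i\int\tr(p_i\Theta_K)\geq\sum_i\int\big(|\beta_i^+|^2+|\gamma_i^+|^2\big)+c\limsup_{a\to+\infty}\int f_a'(\lambda)|d\lambda|^2 .
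\end{equation}
The left side is finite, so each $S_i^+$ is algebraic by Lemma \ref{extend}. By \eqref{CW},
$$\sum_i\deg S_i^+\geq\sum_i\int|\gamma_i^+|^2+c\limsup_{a\to+\infty}\int f_a'(\lambda)|d\lambda|^2 .$$
Since $E$ is optimal, $\deg S_i^+\leq0$ for every $i$. So every term vanishes. On the chosen component $S_i^+=S_j$, which proves the first two claims.

The same argument with $a\to-\infty$ uses the sum of the blocks where $s_\infty=-\infty$. It shows that $\int f_a'(\lambda)|d\lambda|^2\to0$ in that direction too. Integrating over $a$ and using $\int f'=1$ gives \eqref{tail}.
\end{proof}

Since all the $\gamma_j$ vanish, the splitting $E_\infty=\bigoplus E_\infty^j$ is parallel. Its projections are bounded and holomorphic, so it extends over $D_i^\circ$.

We claim that $\phi_j$ has no zero or pole along a divisor in $U\setminus\Sigma$. Otherwise, near a general point of such a divisor $\{z=0\}$, some eigenvalue satisfies $\lambda=k\log|z|^2+O(1)$ with $k\neq0$. Along each radius of a transversal disc, $|\lambda|$ then passes from $a$ to $2a$ within an interval of length $O(a)$ in $\log|z|$. By the Cauchy-Schwarz inequality, $\int_{a<|\lambda|<2a}|d\lambda|^2\geq ca$. This contradicts \eqref{tail}.

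So $\phi_j$ is an isomorphism in codimension one, and it extends to
$$(S_j/S_{j-1})^{**}\simeq E_\infty^j\qquad\text{on }D_i^\circ .$$
The sheaf $S_j/S_{j-1}$ is semistable of degree zero. The limit metric on it is Hermitian-Einstein, and it is smooth on the locally free locus \cite{BS}. It is adapted by \eqref{tail} and Lemma \ref{slow}(i). By Proposition \ref{poly} it splits into adapted metrics on the stable factors, and this parallel splitting again extends over $D_i^\circ$. Thus $E_\infty\simeq\Gr(\uE_i)^{**}$.

The stable factors do not depend on the subsequence, by Section \ref{JH}. Their adapted HYM connections are unique by Proposition \ref{poly}. A parallel isometry between two limits over a Zariski open set extends over $D_i^\circ$. This proves (I). \qed

\subsection{Proof of (II) and (III)}

Put $G=\bigoplus_jS_j/S_{j-1}$. Refining $(S_j)$ to a Seshadri filtration does not change the cycle of $G^{**}/G$ on $D_i^\circ$, because the refinement splits $G^{**}$ there. So it suffices to show that this cycle equals $C_\infty$.

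The limits of the $G_k$ in Lemma \ref{blocks} are products of exterior powers of the $\phi_j$. They therefore vanish nowhere on $U\setminus(\Sigma\cup\Sing G)$. So the complement of $U'$ in $D_i^\circ$ has codimension at least two.

Let $W\subset D_i^\circ$ be an irreducible analytic subset of codimension two. Take a small two-dimensional ball $B$, transversal to $W$ at a general point, with $\partial B\subset U'$. The sheaf $E_\infty$ is locally free along $B$. For small $t$, the gauge transformations giving smooth convergence near $\partial B$ identify $V_t$ with $E_\infty$ over $\partial B$. They define a difference class
$$\xi=[V_t|_B]-[E_\infty|_B]\in K(B,\partial B).$$
By Chern-Weil theory, $\int_B(\ch_2(A_t)-\ch_2(A_\infty))$ converges to the integer $\ch_2(\xi)$. The same holds on nearby parallel slices. Hence the multiplicity of $C_\infty$ along $W$ is $-\ch_2(\xi)$.

Over $\partial B$, the map $g$ is homotopic to its unitary part $u$. By Lemma \ref{blocks}, $u$ converges to a map homotopic to $\bigoplus\phi_j$ composed with the smooth splitting of the filtration. So $\xi$ may be computed with the identification $E|_{\partial B}\simeq G^{**}|_{\partial B}$ given by that splitting.

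Choose a finite locally free resolution of $E$ near $B$. For general $B$ it restricts to a resolution on each fibre $B\times\{\tau\}$. So $\xi$ may be computed at $\tau=0$, where it equals $[G|_B]-[G^{**}|_B]$. Therefore $-\ch_2(\xi)$ is the length of $G^{**}/G$ along $W$. This proves (II).

For (III), let $T=\log|t|^{-1}$. We claim that for each $b$ the medians of $\lambda_b$ on two adjacent components differ by $o(T)$. Suppose instead that they differ by at least $\delta T$ along a sequence. Between them we can find an interval $J$, of length at least $\delta'T$, whose distance from all medians on all components tends to infinity.

Near a general point of the intersection of the two components, $X_t$ is the product of a polydisc and the annulus $\{xy=t\}$. Consider the radial segments of these annuli, which have logarithmic length at most $T$. A set of them of measure bounded below has both ends in fixed compact subsets of the sets $U'$. Along each such segment $\lambda_b$ crosses $J$. Since $\omega$ is K\"ahler on $\X$, the Cauchy-Schwarz inequality gives
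$$\int_{\lambda_b\in J}|d\lambda_b|^2\geq c\,|J|^2/T .$$
By averaging there is a level $c_t$, within distance one of $J$, with $\int f'(\lambda_b-c_t)|d\lambda_b|^2\geq c'>0$. For small $t$ this integrand vanishes on any given compact subset of the sets $U'$.

Repeat the proof of \eqref{ineq} with the function $f(\cdot-c_t)$, keeping this term. It gives $\sum_i\deg S_i^+>0$, where $S_i^+$ is now the sum of the blocks below $c_t$. This contradicts optimality and proves the claim.

If $\uE_j$ is stable, Proposition \ref{noloss} shows that there is only one block on $D_j$. Since $D$ is connected, all medians on all components then agree up to $o(T)$. The functions $\lambda_r$ and $-\lambda_1$ have Laplacian locally bounded below on $U_i$. By \eqref{L1}, $m_1-C\leq\lambda_1\leq\lambda_r\leq m_r+C$ on compact subsets of $U_i$. This proves (III). \qed

\section{Examples}\label{examples}

\noindent\textbf{Example 1.} Let $n=1$ and $\deg V=0$. Then $A_t$ is flat and does not depend on $\omega_t$, so we may use a K\"ahler form on $\X$. There is no bubbling. Each stable factor of $\uE_i$ has a flat unitary metric that is smooth on the orbifold $Z_i$ \cite{MS}. Such a metric is adapted.

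By Theorem \ref{an}, $\rho_t|_{\pi_1(D_i^\circ)}$ converges to the representation of $\pi_1^{\rm orb}(Z_i)$ attached to $\Gr(\uE_i)$. A vanishing cycle is a loop around an orbifold point of order $N$. Since $\mu=0$, Theorem \ref{alg}(I) bounds $N$ in terms of $r$ and the dual graph. This proves Corollary \ref{curves}.

\medskip

\noindent\textbf{Example 2.} Let two curves $D_1,D_2$ meet in $m\geq3$ points. Suppose that $V$ extends to a rank two bundle on $\X$ which is stable of degree zero on $D_2$, and which restricts to $M\oplus M^{-1}$ on $D_1$ with $\deg M=1$. Give $M$ and $M^{-1}$ the weights $\frac12+\frac1m$ and $\frac12-\frac1m$, and use the weight $\frac12$ along $D_2$.

On $Z_1$ we obtain a sum of two orbifold line bundles of degree zero. On $Z_2$, each node changes the degree of a line sub-bundle by $\pm\frac1m$, so that degree is at most $-1+m\cdot\frac1m=0$. The extension is therefore optimal, and $V$ is semistable. If $V_t$ is stable, the monodromy along every vanishing cycle converges to the class of
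$$\mathrm{diag}\big(e^{2\pi\sqrt{-1}/m},\,e^{-2\pi\sqrt{-1}/m}\big).$$
The limit is reducible on $D_1$. On $D_2$ it is not the flat connection of the given stable bundle, since it has non-trivial monodromy around the nodes.

\medskip

\noindent\textbf{Example 3.} Let $\cL=K_\X$ be ample, let $\omega_t$ be the K\"ahler-Einstein metrics, and let $V_t=TX_t$. The relative logarithmic tangent bundle restricts on $D_i$ to the logarithmic tangent bundle of $D_i$ along the double locus. This bundle is semistable of degree zero, because $D_i^\circ$ carries a complete K\"ahler-Einstein metric. So we have an optimal extension of order one.

The limit in Theorem \ref{an} is the Levi-Civita connection of the complete metric. For this metric $|\log(K^{-1}H)|$ grows like $\log\log|\sigma|^{-1}$. So the growth allowed in Definition \ref{adapted} cannot be replaced by boundedness.

\end{document}
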